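\documentclass[10pt,reqno,a4paper]{amsart}
\usepackage{amsthm,mathtools,amssymb,hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbS}{\mathbb{S}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\amp}{\mathfrak{a}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Soliton resolution for the energy-critical NLS]{Soliton resolution below an explicit amplitude for the radial energy-critical Schr\"odinger equation in dimensions five and six}
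\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study radial solutions of
\begin{equation*}
	i\partial_tu+\Delta u+|u|^{\frac4{d-2}}u=0,\qquad d=5,6,
\end{equation*}
that stay bounded in $\dot H^1(\bbR^d)$. We prove that such a solution decomposes, continuously in time, into rescaled ground states $W$ and radiation if and only if the amplitude $|x|^{(d-2)/2}|u|$ is asymptotically below an explicit threshold. The threshold exceeds ten times the amplitude of $W$ for $d=5$ and five times that amplitude for $d=6$. The energy and the number of bubbles are arbitrary. In particular, soliton resolution holds whenever $\limsup\|\nabla u(t)\|_{L^2}$ is at most $8\|\nabla W\|_{L^2}$ for $d=5$, or $4\|\nabla W\|_{L^2}$ for $d=6$. The proof rests on a third-order virial identity whose only indefinite term is quadratic in the phase gradient.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
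\tableofcontents

\section{Introduction}

This paper concerns the focusing energy-critical nonlinear Schr\"odinger equation
\begin{equation}\label{eq:NLS}
	i\partial_tu+\Delta u+f(u)=0,\qquad f(u)\coloneqq|u|^{p-1}u,\qquad p\coloneqq\frac{d+2}{d-2},
\end{equation}
with radial data in $\dot H^1(\bbR^d)$. We set $\kappa\coloneqq(d-2)/2$, so that $p=1+2/\kappa$. The nonzero radial stationary solutions are the bubbles $e^{i\theta}W_\lambda$, where
\begin{equation*}
	W(r)\coloneqq\Big(1+\frac{r^2}{d(d-2)}\Big)^{-\kappa},\qquad W_\lambda(r)\coloneqq\lambda^{-\kappa}W(r/\lambda).
\end{equation*}
The soliton resolution conjecture predicts that a radial solution which stays bounded in $\dot H^1$ is asymptotically a sum of bubbles at separated scales and of a radiation term.

Solutions with energy and kinetic energy below those of $W$ scatter \cite{KM,KV,Dodson}. At the energy of $W$, the radial dynamics was classified by Duyckaerts--Merle \cite{DM} and Li--Zhang \cite{LZ}, and a remaining finite mass assumption was removed in \cite{MMYZZ}. Nakanishi--Roy \cite{NR} treated energies slightly above that of $W$ for $d=3$, leaving open the asymptotics of the solutions that stay near the bubbles. Several kinds of bubbling are known to occur. For $d=3$, one-bubble solutions with a varying scale were constructed in \cite{OP,KimBlowup}. Two-bubble solutions were constructed by Jendrej \cite{Jendrej} for $d\ge7$ and by Jendrej--Li--Xu \cite{JLX} for $d=6$. The last paper describes the conjecture for \eqref{eq:NLS} as completely open. Without symmetry, a counterexample to resolution into fixed profiles was recently given for $d=3$ in \cite{CH}.

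The radial conjecture has been proved for the energy-critical wave equation \cite{DKM1,DKM2,JL} and for the dissipative Ginzburg--Landau equation \cite{Yin}. For these equations $\|\partial_tu\|_{L^2}^2$ is controlled on average, by a virial identity and by dissipation respectively. The usual virial identity for \eqref{eq:NLS} gives no such control. Accordingly, the general decomposition theorems for Schr\"odinger equations \cite{Tao,LS} separate a free wave from a localized part, but do not identify the localized part. Identification has been possible for equations with a self-dual structure; see \cite{KKO}.

At the linear level, Kim \cite{Kim} proved that the linearization of \eqref{eq:NLS} around $W$ has no nonzero embedded eigenvalue. This excludes localized time-periodic oscillations of infinitesimal size. His proof grew out of a search for a virial identity for the phase gradient. Following that idea, we obtain an exact nonlinear identity and use it far from $W$.

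To state the results, let $(T_-,T_+)\ni0$ be the maximal lifespan of a radial solution $u$, and define its asymptotic amplitude by
\begin{equation*}
	\amp(u)\coloneqq
	\begin{cases}
		\displaystyle\limsup_{t\to\infty}\ \sup_{r>0}\ r^\kappa|u(t,r)|,&T_+=\infty,\\[6pt]
		\displaystyle\lim_{\delta\to0}\ \limsup_{t\to T_+}\ \sup_{0<r\le\delta}\ r^\kappa|u(t,r)|,&T_+<\infty.
	\end{cases}
\end{equation*}
We have $\amp(W)=(15/4)^{3/4}<2.7$ for $d=5$ and $\amp(W)=6$ for $d=6$. Our thresholds are
\begin{equation*}
	A_5\coloneqq27,\qquad A_6\coloneqq31.
\end{equation*}
The first theorem is soliton resolution below these thresholds, for both global and blow-up solutions.

\begin{thm}\label{thm:resolution}
	Let $d\in\{5,6\}$, and let $u$ be a radial solution of \eqref{eq:NLS} which is bounded in $\dot H^1$ on $[0,T_+)$ and satisfies $\amp(u)<A_d$. Then there exist an integer $N\ge0$, a radial function $u_+\in\dot H^1$, phases $\theta_j(t)$ and scales $\lambda_j(t)>0$ such that
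	\begin{equation}\label{eq:resolution}
		\lim_{t\to T_+}\Big\|u(t)-u_{\mathrm{rad}}(t)-\sum_{j=1}^Ne^{i\theta_j(t)}W_{\lambda_j(t)}\Big\|_{\dot H^1}=0,\qquad
		\lim_{t\to T_+}\sum_{j=1}^N\frac{\lambda_j(t)}{\lambda_{j+1}(t)}=0.
	\end{equation}
	Here $u_{\mathrm{rad}}(t)=e^{it\Delta}u_+$ and $\lambda_{N+1}(t)=\sqrt t$ if $T_+=\infty$, while $u_{\mathrm{rad}}(t)=u_+$, $\lambda_{N+1}(t)=\sqrt{T_+-t}$ and $N\ge1$ if $T_+<\infty$.

	In particular, this conclusion holds for every radial solution such that
	\begin{equation}\label{eq:kinetic}
		\limsup_{t\to T_+}\|\nabla u(t)\|_{L^2}^2\le
		\begin{cases}
			64\|\nabla W\|_{L^2}^2,&d=5,\\
			16\|\nabla W\|_{L^2}^2,&d=6.
		\end{cases}
	\end{equation}
\end{thm}

Conversely, \eqref{eq:resolution} implies $\amp(u)\in\{0,\amp(W)\}$, whatever $N$ and $u_+$ are. Thus $\amp(u)<A_d$ is necessary and sufficient for soliton resolution, and every bounded radial solution satisfies
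\begin{equation*}
	\amp(u)\in\{0,\amp(W)\}\cup[A_d,\infty).
\end{equation*}
Theorem~\ref{thm:resolution} does not prove the full radial conjecture, since we do not exclude bounded solutions with $\amp(u)\ge A_d$.

The second theorem is a nonlinear and nonperturbative counterpart of the radial case of \cite[Theorem~1.2]{Kim}. We write $u_-$ for the radiation obtained by applying Theorem~\ref{thm:resolution} backward in time.

\begin{thm}\label{thm:rigidity}
	Let $d\in\{5,6\}$, and let $u\not\equiv0$ be a radial solution of \eqref{eq:NLS} which is bounded in $\dot H^1$ on $(T_-,T_+)$ and satisfies $\sup_{t,r}r^\kappa|u(t,r)|<A_d$. If $u_+=u_-=0$, then $u\equiv e^{i\theta}W_\lambda$ for some constants $\theta,\lambda$. This is the case if the orbit of $u$ is precompact in $\dot H^1$ modulo scaling.
\end{thm}

Hence every collision of bubbles that takes place below the threshold is inelastic.

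\subsection{Notation}

From now on $d\in\{5,6\}$. Thus $\kappa>1$ and $p\ge2$. We regard $f'(z)$ as a real-linear map of $\bbC$. It is a locally Lipschitz function of $z$, and $f'(0)=0$. We write $A\lesssim B$ or $A=O(B)$ if $|A|\le CB$.

We write $r=|x|$ and $s=\log r$. For functions of $s$, primes denote $s$-derivatives, $D=-i\partial_s$, integrals are over $\bbR$, and
\begin{equation*}
	\langle g,h\rangle\coloneqq\Re\int\overline gh\,ds,\qquad \|g\|^2\coloneqq\langle g,g\rangle,\qquad
	\|g\|_{H^1}^2\coloneqq\|g'\|^2+\kappa^2\|g\|^2.
\end{equation*}
The Fourier transform is unitary. For radial functions on $\bbR^d$, we write $(g,h)_d\coloneqq\Re\int_0^\infty\overline gh\,r^{d-1}dr$.

We use the standard local theory of \eqref{eq:NLS} \cite{CW,TV,KVnotes}. Data in $\dot H^1$ give a unique maximal solution in $C_t\dot H^1$ whose $L^{2(d+2)/(d-2)}_{t,x}$ norm is finite on compact time intervals. On such intervals the solution depends continuously on the data in $C_t\dot H^1$. Data in $H^2$ give a solution in $C_tH^2\cap C^1_tL^2$ on the whole lifespan. The last fact follows from the Strichartz estimates, because $p\ge2$ allows the equation to be differentiated twice. We also use the smoothing estimate \cite{KY}
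\begin{equation}\label{eq:kato}
	\int_\bbR\big\||x|^{-1}e^{it\Delta}\psi\big\|_{L^2(\bbR^d)}^2dt\lesssim\|\psi\|_{L^2(\bbR^d)}^2.
\end{equation}

\section{Third-order virial identity and repulsive structure}\label{sec:virial}

For radial solutions, our starting point is the formal identity
\begin{equation}\label{eq:formal}
	\begin{aligned}
		-\frac12\frac d{dt}\Im\int_{\bbR^d}&\Big(\Delta\overline u+\frac{d+2}d|u|^{p-1}\overline u\Big)x\cdot\nabla u\,dx\\
		&=\int_{\bbR^d}|\partial_tu|^2dx-\int_{\bbR^d}\partial_t(|u|^{p-1})\,x\cdot\Im(\overline u\nabla u)\,dx.
	\end{aligned}
\end{equation}
In the fluid variables $u=\sqrt\rho e^{i\theta}$, we have $\Im(\overline u\nabla u)=\rho\nabla\theta$ and $\partial_t\rho=-2\operatorname{div}(\rho\nabla\theta)$. The last term of \eqref{eq:formal} is therefore quadratic in the phase gradient. In this section we derive the identity and show that the first term on the right dominates the second when the amplitude is at most $A_d$.

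We pass to the Emden--Fowler variables. The \emph{cylindrical form} of a radial function $u$ is $v(s)\coloneqq r^\kappa u(r)$. The map $u\mapsto v$ is an isomorphism from $\dot H^1_{\mathrm{rad}}(\bbR^d)$ onto $H^1(\bbR)$, with $(\partial_ru,\partial_ru)_d=\|v\|_{H^1}^2$. It turns scalings into translations, and \eqref{eq:NLS} into
\begin{equation}\label{eq:cylinder}
	\partial_tv=ie^{-2s}\calR(v),\qquad \calR(v)\coloneqq v''-\kappa^2v+f(v).
\end{equation}
The amplitude becomes the supremum norm, and
\begin{equation}\label{eq:sobolev}
	\|v\|_{L^\infty}^2\le\int|v||v'|\,ds\le\frac1{2\kappa}\|v\|_{H^1}^2.
\end{equation}
The cylindrical form $\calW$ of $W$ is a translate of $(\kappa(\kappa+1))^{\kappa/2}\operatorname{sech}^\kappa s$. Hence
\begin{equation}\label{eq:W norm}
	\|\calW\|_{H^1}^2=\int\calW^{p+1}ds=
	\begin{cases}
		(15/4)^{5/2}\cdot3\pi/8<32.1,&d=5,\\
		216\cdot16/15=230.4,&d=6.
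	\end{cases}
\end{equation}

Up to the factor $|\bbS^{d-1}|$, the functional in \eqref{eq:formal} is
\begin{equation*}
	I(w)\coloneqq-\frac12\Im\int\Big(\overline w''-\kappa^2\overline w+\frac{d+2}d\overline{f(w)}\Big)w'\,ds,\qquad w\in H^2(\bbR).
\end{equation*}
It is modelled on the third-order conservation law of the cubic NLS on the line \cite{ZS}. We call $w\in H^2(\bbR)$ \emph{admissible} if $e^{-s}w$ and $e^{-s}\calR(w)$ belong to $H^2(\bbR)$. For such $w$ we have $e^{-s}w\in H^3$, and we write
\begin{equation*}
	b\coloneqq\calR(w),\qquad J\coloneqq\Im(\overline ww'),\qquad\text{so that}\qquad J'=\Im(\overline wb).
\end{equation*}
The right-hand side of \eqref{eq:formal} becomes
\begin{equation*}
	\calF(w)\coloneqq\int e^{-2s}\big(|b|^2+(p-1)|w|^{p-3}JJ'\big)ds.
\end{equation*}
Expressions containing $|w|^{p-3}J$ are understood to be zero where $w=0$.

\begin{lem}\label{lem:variation}
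	Let $w$ be admissible and $e^sk\in H^2$. The first variation of $I$ in the direction $k$ is
	\begin{equation}\label{eq:variation}
		dI(w)k=-\Im\int\overline k\big(b'+i(p-1)|w|^{p-3}Jw\big)ds.
	\end{equation}
	Consequently, with a constant depending only on $\|w\|_{L^\infty}$,
	\begin{equation}\label{eq:variation bounds}
		dI(w)(ie^{-2s}b)=\calF(w),\qquad |dI(w)k|\lesssim\|e^sk\|\,\|e^{-s}b\|_{H^1}.
	\end{equation}
\end{lem}

\begin{proof}
	A real-linear map $T$ of $\bbC$ satisfies $\Im(\overline{Tk}\,l)+\Im(\overline k\,Tl)=(\operatorname{tr}T)\Im(\overline kl)$, and $\operatorname{tr}f'(w)=(p+1)|w|^{p-1}$. After one integration by parts, the variation of $\Im\int\overline{f(w)}w'$ is therefore $(p+1)\Im\int|w|^{p-1}\overline kw'$. The variation of $\Im\int(\overline w''-\kappa^2\overline w)w'$ is $2\Im\int\overline k(w'''-\kappa^2w')$. Since $\frac{d+2}d(p+1)=2p$, we obtain
	\begin{equation*}
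		dI(w)k=-\Im\int\overline k\big(w'''-\kappa^2w'+p|w|^{p-1}w'\big)ds.
	\end{equation*}
	This is \eqref{eq:variation}, because $p|w|^{p-1}w'-f'(w)w'=i(p-1)|w|^{p-3}Jw$.

	Taking $k=ie^{-2s}b$ and using $\Re\int e^{-2s}\overline bb'=\int e^{-2s}|b|^2$ gives the first part of \eqref{eq:variation bounds}. For the second part, the function $j=e^{-s}J\in H^1$ satisfies
	\begin{equation*}
		\|j\|\le\|j'+j\|=\|e^{-s}J'\|\le\|w\|_{L^\infty}\|e^{-s}b\|.
	\end{equation*}
	Since $|w|^{p-2}$ is bounded, the estimate follows from \eqref{eq:variation}.
\end{proof}

We now establish the repulsive structure. The stationary equation $\calR(w)=0$ has two first integrals, the flux $J$ and the Hamiltonian. Along a general function $w$, their derivatives are linear in $b$. We subtract from the integrand of $\calF$ the derivative of a suitable nonlinear function of these two quantities.

\begin{prop}\label{prop:coercive}
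	There is $c_0>0$ with the following property. If $w$ is admissible and $|w|\le A_d$ on $(-\infty,s_0)$, where $s_0\in(-\infty,\infty]$, then
	\begin{equation}\label{eq:coercive}
		\calF(w)\ge c_0\|e^{-s}b\|^2-C_*e^{-2s_0}.
	\end{equation}
	The constant $C_*$ depends only on an upper bound for $\|w\|_{H^1}$.
\end{prop}

\begin{proof}
	\textbf{Step 1.} We reduce \eqref{eq:coercive} to a pointwise inequality. Let $a\coloneqq|w|$ and
	\begin{equation*}
		U(a)\coloneqq\frac2{p+1}a^{p+1}-\kappa^2a^2+B,\qquad B\coloneqq\frac{\kappa^{2\kappa+2}}{\kappa+1}.
	\end{equation*}
	The constant $B$ is chosen so that $\min U=0$. We define
	\begin{equation*}
		h\coloneqq\sqrt{|w'|^2+U(a)},\qquad \tau\coloneqq\big(1-\sqrt B/h\big)_+\in[0,1),
	\end{equation*}
	with $\tau=0$ if $h=0$. Then $(h^2)'=2\Re(\overline w'b)$, and
	\begin{equation}\label{eq:tau}
		(1-\tau)^2|w'|^2\le B,\qquad \tau\sqrt U\ge\sqrt U-\sqrt B.
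	\end{equation}
	Next, let $\Gamma(y)\coloneqq\min\{\gamma_0y,\gamma_1y+K\}$, and let $L\coloneqq K/(\gamma_0-\gamma_1)$ be the location of its corner. The constants are
	\begin{equation*}
		\begin{array}{c|cccc}
			&B&\gamma_0&\gamma_1&K\\ \hline
			d=5&243/80&1/6&1/12&243/4\\
			d=6&64/3&1/8+\mu&1/48&56
		\end{array}
	\end{equation*}
	where $\mu>0$ is a small number fixed in Step 4. For $\vartheta\in(0,1)$, we set
	\begin{equation*}
		\Psi\coloneqq\Gamma(J^2)+2\vartheta\big(h-\sqrt B\big)_+^2\ge0.
	\end{equation*}
	We claim that, for $\vartheta$ close to $1$ and almost everywhere on $(-\infty,s_0)$,
	\begin{equation}\label{eq:pointwise}
		\vartheta|b|^2+(p-1)|w|^{p-3}JJ'-\Psi'+2\Psi\ge0.
	\end{equation}

	This implies the proposition. Indeed, $U(a)\le B$ for small $a$, so $\Psi\lesssim|w'|^2$ near $-\infty$, and $e^{-2s}\Psi\to0$ there. Multiplying \eqref{eq:pointwise} by $e^{-2s}$ and integrating, we get
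	\begin{equation*}
		\int_{-\infty}^{s_0}e^{-2s}\big(\vartheta|b|^2+(p-1)|w|^{p-3}JJ'\big)ds\ge0.
	\end{equation*}
	On $(s_0,\infty)$ we use $(p-1)|w|^{p-3}|JJ'|\le\vartheta|b|^2+C|w'|^2$. Together these give \eqref{eq:coercive} with $c_0=1-\vartheta$.

	Almost everywhere on $\{w=0\}$ we have $w'=w''=0$, and \eqref{eq:pointwise} is trivial. Where $w\ne0$, we write
	\begin{equation*}
		\overline ww'/a=X+iY,\qquad \overline wb/a=b_1+ib_2,
	\end{equation*}
	so that $J=aY$, $J'=ab_2$ and $(h^2)'=2(Xb_1+Yb_2)$. Let
	\begin{equation*}
		g_j\coloneqq\kappa^{-1}a^{p-1}-\gamma_ja^2\qquad(j=0,1),
	\end{equation*}
	and put $g\coloneqq g_0$ if $J^2\le L$ and $g\coloneqq g_1$ otherwise. Almost everywhere, the left-hand side of \eqref{eq:pointwise} equals
	\begin{align*}
		&\vartheta|b|^2+2gYb_2-4\vartheta\tau(Xb_1+Yb_2)+2\Gamma(J^2)+4\vartheta\tau^2(X^2+Y^2+U)\\
		&\quad=\vartheta(b_1-2\tau X)^2+\vartheta\big(b_2+(g/\vartheta-2\tau)Y\big)^2
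		+(4\tau g-g^2/\vartheta)Y^2+2\Gamma(J^2)+4\vartheta\tau^2U.
	\end{align*}
	It therefore suffices to find $\delta>0$ such that, for $0<a\le A_d$,
	\begin{equation}\label{eq:algebraic}
		(4\tau g-g^2)Y^2+2\Gamma(J^2)+4\tau^2U\ge\delta(g^2Y^2+\tau^2U),
	\end{equation}
	and then to take $\vartheta$ with $1/\vartheta-1\le\delta$ and $4(1-\vartheta)\le\delta$.

	\textbf{Step 2.} We eliminate $Y$. Define
	\begin{equation*}
		m\coloneqq2\gamma_0+\frac{4\tau g_0-g_0^2}{a^2},\qquad P\coloneqq4g_1+2\gamma_1a^2-g_1^2.
	\end{equation*}
	We show that \eqref{eq:algebraic} follows if, for some $\delta'>0$,
	\begin{align}
		Lm+4\tau^2U&\ge\delta',\label{eq:C1}\\
		P-\frac{2B}K(g_1)_+^2&\ge\delta'g_1^2,\label{eq:C2}
	\end{align}
	for all $0<a\le A_d$ and all $\tau\in[0,1]$ with $\tau\sqrt U\ge\sqrt U-\sqrt B$. Note that $|g_j|\lesssim a$ and $U\lesssim1$ in this range.

	If $J^2\le L$, the left-hand side of \eqref{eq:algebraic} is
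	\begin{equation*}
		mJ^2+4\tau^2U=\frac{J^2}L(Lm+4\tau^2U)+\Big(1-\frac{J^2}L\Big)4\tau^2U.
	\end{equation*}
	By \eqref{eq:C1}, this controls $J^2+\tau^2U$, and $g_0^2Y^2\lesssim J^2$. If $J^2>L$, we put $\sigma=1-\tau$ and use $\sigma^2Y^2\le B$ from \eqref{eq:tau}. The left-hand side of \eqref{eq:algebraic} is then
	\begin{align*}
		(P-4\sigma g_1)Y^2+2K+4\tau^2U
		&\ge\Big(P-4\sigma g_1+\frac{2K}B\sigma^2\Big)Y^2+4\tau^2U\\
		&\ge\Big(P-\frac{2B}K(g_1)_+^2\Big)Y^2+4\tau^2U,
	\end{align*}
	and \eqref{eq:C2} applies.

	\textbf{Step 3.} We verify \eqref{eq:C1} and \eqref{eq:C2} for $d=5$. With $q\coloneqq a^{2/3}\in(0,9]$, we have $L=729$, $2B/K=1/10$, and
	\begin{equation*}
		U=\frac35q^5-\frac94q^3+B,\qquad
		m=\frac13-\frac{q(4-q)^2}{36}+\frac{2\tau(4-q)}{3q},\qquad g_1=\frac{q^2(8-q)}{12}.
	\end{equation*}
	For $q\le4$, the bound $q(4-q)^2\le256/27$ gives $m\ge\frac13-\frac{64}{243}>0$. For $4\le q\le5$, we have $m\ge\frac13-\frac5{36}-\frac2{15}>0$. For $5\le q\le9$, we have $m\ge-7$ and $\sqrt U-\sqrt B\ge39-2$, so
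	\begin{equation*}
		Lm+4\tau^2U\ge-5103+4\cdot37^2>0.
	\end{equation*}
	This proves \eqref{eq:C1}.

	For $q<8$, the arithmetic--geometric mean inequality gives
	\begin{equation*}
		\frac P{g_1^2}+1=2\cdot\frac{24}{q^2(8-q)}+\frac{24}{q(8-q)^2}
		\ge\frac{72}{(q^5(8-q)^4)^{1/3}}\ge\frac{72}{65.3}>1+\frac1{10},
	\end{equation*}
	because $q^5(8-q)^4\le(40/9)^5(32/9)^4<65.3^3$. For $8\le q\le9$, we have $g_1\le0$ and
	\begin{equation*}
		\frac P{a^2}=\frac16-\frac{q-8}{3q}-\frac{q(q-8)^2}{144}\ge\frac16-\frac1{27}-\frac1{16}>0.
	\end{equation*}
	This proves \eqref{eq:C2}.

	\textbf{Step 4.} We verify the same inequalities for $d=6$. Here $2B/K=16/21$ and
	\begin{equation*}
		U=\frac23(a-4)^2(a+2),\qquad g_1=\frac{a(24-a)}{48}.
	\end{equation*}
	For $a<24$, we have $a(24-a)^2\le2048$, and hence
	\begin{equation*}
		\frac P{g_1^2}+1=2\cdot\frac{96}{a(24-a)}+\frac{96}{(24-a)^2}
		\ge\frac{288}{2048^{2/3}}>1.78>1+\frac{16}{21}.
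	\end{equation*}
	For $24\le a\le31$, we have $g_1\le0$ and
	\begin{equation*}
		\frac P{a^2}=\frac1{24}-\frac{a-24}{12a}-\frac{(a-24)^2}{2304}\ge\frac1{24}-\frac7{372}-\frac{49}{2304}>0.
	\end{equation*}
	This proves \eqref{eq:C2}.

	For \eqref{eq:C1}, we first take $\mu=0$ and $1\le a\le31$. Then $L=537.6<540$ and
	\begin{equation*}
		m=\frac14-\frac{(a-4)^2}{64}-\frac{\tau(a-4)}{2a}.
	\end{equation*}
	This is positive for $1\le a\le4$, and at least $\frac3{16}-\frac16>0$ for $4\le a\le6$. For $a\ge6$, the function $\sqrt U=(a-4)\sqrt{2(a+2)/3}$ is convex, with value $\sqrt B$ and slope $3\sqrt3/2$ at $a=6$. Thus $z\coloneqq\tau\sqrt U$ satisfies
	\begin{equation*}
		a-4\le2+\frac{2z}{3\sqrt3},\qquad \frac{\tau(a-4)}{2a}=\frac z{2a\sqrt{2(a+2)/3}}\le\frac z{16\sqrt3}.
	\end{equation*}
	It follows that
	\begin{equation*}
		m+\frac{4z^2}L\ge\frac3{16}-\frac{5z}{48\sqrt3}+\Big(\frac4{540}-\frac1{432}\Big)z^2>0,
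	\end{equation*}
	since the discriminant is $\frac{25}{6912}-\frac{11}{2880}<0$. So $Lm+4\tau^2U>0$ on the compact set of allowed pairs $(a,\tau)$ with $1\le a\le31$. This persists for a small $\mu>0$, which we now fix. Finally, for $0<a\le1$ we have $0\le g_0\le a/2$, so $m\ge2\gamma_0-\frac14=2\mu$. This proves \eqref{eq:C1}.
\end{proof}

\section{Monotonicity in the energy space}\label{sec:monotonicity}

The functional $I$ is not bounded in terms of the energy norm. We therefore evaluate it on a nonlinear regularization of $v$ which leaves stationary solutions unchanged. This creates an error at high frequencies in $s$. We compensate for it by a propagation estimate for a function of the dilation generator, in the spirit of Liu--Soffer \cite{LS}.

The resulting monotone quantity controls the $\dot H^1$-gradient of the energy,
\begin{equation*}
	\zeta\coloneqq u-(-\Delta)^{-1}f(u)\in\dot H^1,
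\end{equation*}
whose cylindrical form is $-(\kappa^2-\partial_s^2)^{-1}\calR(v)$.

\begin{prop}\label{prop:monotone}
	Let $M>0$ and $0<A<A_d$. There exist a constant $C_*$ and a bounded continuous function $\calI$ on $\{\|v\|_{H^1}<M\}$, satisfying
	\begin{equation}\label{eq:I small}
		|\calI(v)|\lesssim\|\calR(v)\|_{H^{-1}}^{1/2},
	\end{equation}
	with the following property. Let $s_0\in(-\infty,\infty]$, and let $u$ be a radial solution on $[t_1,t_2]$ whose cylindrical form obeys
	\begin{equation}\label{eq:hypothesis}
		\sup_{t}\|v(t)\|_{H^1}<M,\qquad \sup_t\sup_{s<s_0}|v(t,s)|<A.
	\end{equation}
	Then $\calM(t)\coloneqq\calI(v(t))+C_*e^{-2s_0}t$ is nondecreasing, and for $\varphi\in C_c^\infty(\bbR)$,
	\begin{align}
		\big\|e^{-it_2\Delta}\zeta(t_2)-e^{-it_1\Delta}\zeta(t_1)\big\|_{\dot H^1}^2&\lesssim\calM(t_2)-\calM(t_1),\label{eq:zeta}\\
		\Big|\int\big(v(t_2)-v(t_1)\big)\varphi\,ds\Big|^2&\lesssim(t_2-t_1)\big(\calM(t_2)-\calM(t_1)\big)\|e^{-s}\varphi\|_{H^1}^2.\label{eq:holder}
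	\end{align}
	All constants depend only on $M$ and $A$.
\end{prop}

\begin{proof}
	We use a small parameter $\eps>0$, which is fixed at the end of Step 3. Until then, implicit constants do not depend on $\eps$.

	\textbf{Step 1.} We define the regularization. Given $\|v\|_{H^1}<M$, we solve
	\begin{equation}\label{eq:regularization}
		w-\eps^2\calR(w)=v.
	\end{equation}
	Let $G_\eps\coloneqq(1-\eps^2\partial_s^2)^{-1}$, the convolution with $(2\eps)^{-1}e^{-|s|/\eps}$. Then \eqref{eq:regularization} reads
	\begin{equation*}
		w=G_\eps\big(v+\eps^2(f(w)-\kappa^2w)\big).
	\end{equation*}
	Since $f$ is Lipschitz on bounded subsets of $H^1$, the contraction principle gives a unique solution with $\|w\|_{H^1}\le2M$. By \eqref{eq:regularization}, the map $v\mapsto w$ is bounded and continuous into $H^2$. Moreover,
	\begin{equation*}
		\|w-v\|_{L^\infty}\le\|G_\eps v-v\|_{L^\infty}+O(\eps^2)\lesssim\eps^{1/2}.
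	\end{equation*}
	For small $\eps$, \eqref{eq:hypothesis} therefore gives $|w|\le A_d$ on $(-\infty,s_0)$.

	We will use operators $1-\eps^2(\partial_s^2+V)$, where $V(s)$ is a real-linear map with $\|V\|_{L^\infty}\lesssim1$. For $|\sigma|\le1$, the operator $G_\eps$ is uniformly bounded on $e^{\sigma s}L^2$. By a Neumann series, $1-\eps^2(\partial_s^2+V)$ is invertible on each of these spaces. The inverses are uniformly bounded, agree on intersections, take values in $e^{\sigma s}H^2$, and depend continuously on $V\in L^\infty$.

	In Steps 2--4 we assume that $u\in C_tH^2\cap C_t^1L^2$. By the Hardy and Rellich inequalities, $e^{-s}v\in C_tH^2$. Also $e^sv\in C_t^1L^2$. The identities
	\begin{equation*}
		\big(1-\eps^2(\partial_s^2-\kappa^2+|w|^{p-1})\big)w=v,\qquad b=\calR(w)=\eps^{-2}(w-v)
	\end{equation*}
	show that $e^{-s}w$ and $e^{-s}b$ belong to $C_tH^2$. In particular, $w(t)$ is admissible. Taking difference quotients in \eqref{eq:regularization} shows that $e^sw\in C^1_tH^2$. We have
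	\begin{equation}\label{eq:two operators}
		\big(1-\eps^2(\partial_s^2+V_1)\big)b=\calR(v),\qquad
		\big(1-\eps^2(\partial_s^2+V_2)\big)\partial_tw=ie^{-2s}\calR(v),
	\end{equation}
	where $V_1\coloneqq-\kappa^2+\int_0^1f'(v+\sigma(w-v))d\sigma$ and $V_2\coloneqq-\kappa^2+f'(w)$.

	We write
	\begin{equation*}
		\eta\coloneqq e^{-s}\calR(v),\qquad \beta\coloneqq e^{-s}b,\qquad
		\|g\|_{\pm}\coloneqq\|(1+\eps^2D^2)^{\pm1/2}g\|.
	\end{equation*}
	The first identity in \eqref{eq:two operators} gives $\beta-G_\eps\eta=\eps^2G_\eps(2\partial_s+1+V_1)\beta$. Since $\|G_\eps\eta\|_+=\|\eta\|_-$, it follows that
	\begin{equation}\label{eq:beta eta}
		\|\beta-G_\eps\eta\|_+\lesssim\eps\|\beta\|_+,\qquad \|\eta\|_-=(1+O(\eps))\|\beta\|_+.
	\end{equation}

	\textbf{Step 2.} We differentiate $I(w)$. By \eqref{eq:two operators}, the function $k\coloneqq\partial_tw-ie^{-2s}b$ solves
	\begin{equation*}
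		\big(1-\eps^2(\partial_s^2+V_2)\big)k=\eps^2e^{-2s}\big(-4ib'+4ib+V_2(ib)-iV_1b\big).
	\end{equation*}
	Hence $\|e^sk\|\lesssim\eps^2\|\beta\|_{H^1}$. Because $e^sw\in C_t^1H^2$, $e^{-s}w\in C_tH^2$ and $w\in C_tL^\infty$, the function $I(w(t))$ is differentiable, with derivative $dI(w)\partial_tw$. Lemma~\ref{lem:variation} and Proposition~\ref{prop:coercive} give a constant $C_1\ge1$, independent of $\eps$, such that
	\begin{equation}\label{eq:low}
		\frac d{dt}I(w)=\calF(w)+dI(w)k\ge c_0\|\beta\|^2-C_1\eps^2\big(\|\beta'\|^2+\|\beta\|^2\big)-C_*e^{-2s_0}.
	\end{equation}

	\textbf{Step 3.} We compensate for the term $\eps^2\|\beta'\|^2$. Define
	\begin{equation*}
		\omega(\xi)\coloneqq\int_0^\xi\frac{\eps^2y^2}{(1+\eps^2y^2)^2}dy,\qquad
		\chi(\xi)\coloneqq\frac{\omega(\xi)}{\xi^2+\kappa^2},\qquad
		\widetilde I(v)\coloneqq\langle\chi(D)\calR(v),\calR(v)\rangle.
	\end{equation*}
	The symbol $\chi$ is real on $\bbR$ and holomorphic for $|\Im\xi|<\kappa$. It decays like $|\xi|^{-2}$ in this strip, so $\widetilde I$ is a bounded quadratic form of $\calR(v)\in H^{-1}$. For real $\xi$, we have
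	\begin{equation}\label{eq:symbol 1}
		\Im\omega(\xi+i)=\int_0^1\Re\omega'(\xi+i\sigma)d\sigma
		=\frac{\eps^2\xi^2}{(1+\eps^2\xi^2)^2}+O\Big(\frac\eps{1+\eps^2\xi^2}\Big).
	\end{equation}
	Since $|\omega(\xi\pm i)|\lesssim\min\{\eps^2(1+|\xi|)^3,\eps^{-1}\}$ and $\kappa>1$, we also have
	\begin{equation}\label{eq:symbol 2}
		|\chi(\xi\pm i)|\lesssim\frac\eps{1+\eps^2\xi^2}.
	\end{equation}

	Now $e^{-s}\chi(D)\calR(v)=\chi(D-i)\eta\in C_tH^2$, while \eqref{eq:cylinder} gives
	\begin{equation*}
		e^s\partial_t\calR(v)=-i\big((D+i)^2+\kappa^2\big)\eta+f'(v)(i\eta)\in C_tH^{-2}.
	\end{equation*}
	Using $\overline{\chi(\xi-i)}=\chi(\xi+i)$, we obtain
	\begin{equation*}
		\frac d{dt}\widetilde I(v)=2\int\Im\omega(\xi+i)\,|\widehat\eta(\xi)|^2d\xi+2\langle\chi(D-i)\eta,f'(v)(i\eta)\rangle.
	\end{equation*}
	The coefficient $f'(v)$ is bounded in $L^\infty$, and its derivative is bounded in $L^2$. As $\|g\|_{L^\infty}\lesssim\eps^{-1/2}\|g\|_+$, multiplication by $f'(v)$ is uniformly bounded for $\|\cdot\|_+$. By duality, the same holds for $\|\cdot\|_-$. By \eqref{eq:symbol 2}, the last term is thus $O(\eps\|\eta\|_-^2)$. With \eqref{eq:symbol 1} and \eqref{eq:beta eta}, this yields
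	\begin{equation}\label{eq:high}
		\frac d{dt}\widetilde I(v)=2\eps^2\|(G_\eps\eta)'\|^2+O(\eps\|\eta\|_-^2)=2\eps^2\|\beta'\|^2+O(\eps\|\beta\|_+^2).
	\end{equation}

	We set $\calI(v)\coloneqq I(w)+C_1\widetilde I(v)$. Since $\|\beta\|_+^2=\|\beta\|^2+\eps^2\|\beta'\|^2$ and $c_0\le1\le C_1$, \eqref{eq:low} and \eqref{eq:high} give $\frac d{dt}\calM\ge(c_0-O(\eps))\|\beta\|_+^2$. We fix $\eps$ small and conclude from \eqref{eq:beta eta} that
	\begin{equation}\label{eq:morawetz}
		\int_{t_1}^{t_2}\|\eta(t)\|_{H^{-1}}^2dt\lesssim\calM(t_2)-\calM(t_1).
	\end{equation}

	\textbf{Step 4.} We prove \eqref{eq:zeta} and \eqref{eq:holder}. The latter follows from $\partial_tv=ie^{-s}\eta$, \eqref{eq:morawetz} and the Cauchy--Schwarz inequality.

	For \eqref{eq:zeta}, let $\psi(t)=e^{it\Delta}\psi_0$ with $\psi_0$ a radial Schwartz function, and let $\psi_{\mathrm c}$ be the cylindrical form of $\psi$. We have $(\partial_r\zeta,\partial_r\psi)_d=-(u,\Delta\psi)_d-(f(u),\psi)_d$. Differentiating and using $\Delta u+f(u)=-i\partial_tu$, we find
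	\begin{equation*}
		\frac d{dt}(\partial_r\zeta,\partial_r\psi)_d=-(f'(u)\partial_tu,\psi)_d=-\langle f'(v)(i\eta),e^{-s}\psi_{\mathrm c}\rangle.
	\end{equation*}
	The right-hand side is $O(\|\eta\|_{H^{-1}}\|e^{-s}\psi_{\mathrm c}\|_{H^1})$. Furthermore,
	\begin{equation*}
		\|(e^{-s}\psi_{\mathrm c})'\|^2+(\kappa-1)^2\|e^{-s}\psi_{\mathrm c}\|^2=(r^{-1}\partial_r\psi,r^{-1}\partial_r\psi)_d.
	\end{equation*}
	By \eqref{eq:kato} applied to $\nabla\psi_0$, the time integral of $\|e^{-s}\psi_{\mathrm c}\|_{H^1}^2$ is $O(\|\psi_0\|_{\dot H^1}^2)$. Integrating over $[t_1,t_2]$, using \eqref{eq:morawetz}, and taking the supremum over $\|\psi_0\|_{\dot H^1}\le1$ gives \eqref{eq:zeta}.

	\textbf{Step 5.} We remove the regularity assumption. Approximate $u(t_1)$ in $\dot H^1$ by radial $H^2$ data. The corresponding solutions converge to $u$ in $C([t_1,t_2];\dot H^1)$. By \eqref{eq:sobolev}, they eventually satisfy the strict inequalities \eqref{eq:hypothesis}. Both $\calI$ and $u\mapsto\zeta$ are continuous in the energy space. Hence monotonicity, \eqref{eq:zeta} and \eqref{eq:holder} pass to the limit.

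	It remains to check \eqref{eq:I small}. The first identity in \eqref{eq:two operators} holds for every $v$ in the ball, and it gives $\|b\|\lesssim\|\calR(v)\|_{H^{-1}}\lesssim1$. Since $\|J\|_{L^1}\lesssim1$ and $\|J\|_{L^\infty}\le\|w\|\|b\|$, we have $\|J\|\lesssim\|b\|^{1/2}$. As $|w|^{p-1}$ is bounded in $L^2$,
	\begin{equation*}
		|I(w)|=\Big|\frac12\Im\int\overline bw'\,ds+\frac1d\int|w|^{p-1}J\,ds\Big|\lesssim\|b\|^{1/2}.
	\end{equation*}
	Together with $|\widetilde I(v)|\lesssim\|\calR(v)\|_{H^{-1}}^2$, this proves \eqref{eq:I small}.
\end{proof}

\section{Resolution and rigidity}\label{sec:resolution}

We will show that, after the radiation is subtracted, the solution is a Palais--Smale sequence along every sequence of times tending to $T_+$. Such sequences are described by the global compactness theorem of Struwe \cite{Struwe}. We include the short proof of the version that we need.

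\begin{lem}\label{lem:PS}
	Let $g_n$ be bounded in $H^1(\bbR)$, and suppose that $\calR(g_n)\to0$ in $H^{-1}$. Along a subsequence, there exist $N\ge0$, phases $\theta_j$ and centers $s_{j,n}$, with $|s_{j,n}-s_{k,n}|\to\infty$ for $j\ne k$, such that
	\begin{equation*}
		g_n-\sum_{j=1}^Ne^{i\theta_j}\calW(\cdot-s_{j,n})\to0\quad\text{in }H^1.
	\end{equation*}
\end{lem}

\begin{proof}
	For bounded arguments, $|f(y+z)-f(y)-f(z)|\lesssim|y||z|$. Weak convergence in $H^1$ implies locally uniform convergence. Therefore, if $g\in H^1$ and $k_n\rightharpoonup0$ in $H^1$, then
	\begin{equation}\label{eq:splitting}
		\calR(g+k_n)-\calR(g)-\calR(k_n)\to0\quad\text{in }L^2.
	\end{equation}

	If $\|g_n\|_{L^\infty}\to0$, then $\|g_n\|_{H^1}^2=\int|g_n|^{p+1}-\langle\calR(g_n),g_n\rangle\to0$, and we take $N=0$. Otherwise, a subsequence of translates $g_n(\cdot+s_{1,n})$ converges weakly to some $g\ne0$ with $\calR(g)=0$. The two first integrals $\Im(\overline gg')$ and $|g'|^2+U(|g|)-B$ vanish. Thus $g$ has no zeros and has constant phase, and $|g|$ is a translate of $\calW$. After shifting $s_{1,n}$, we may assume $g=e^{i\theta_1}\calW$.

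	By \eqref{eq:splitting}, the sequence $g_n-g(\cdot-s_{1,n})$ again satisfies the hypotheses. Its squared norm is smaller by $\|\calW\|_{H^1}^2+o(1)$, so iteration stops after finitely many steps. Each remainder tends weakly to zero around the earlier centers, which forces the centers to separate.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:resolution}]
	By \eqref{eq:sobolev} and \eqref{eq:W norm}, condition \eqref{eq:kinetic} gives $\amp(u)^2\le64\cdot32.1/3<27^2$ for $d=5$, and $\amp(u)^2\le16\cdot230.4/4<31^2$ for $d=6$. It is thus enough to prove the first assertion.

	Choose $A\in(\amp(u),A_d)$. Then \eqref{eq:hypothesis} holds on some interval $[t_0,T_+)$, with $s_0=\infty$ if $T_+=\infty$ and with a finite $s_0$ otherwise. In both cases $\calM$ is bounded and nondecreasing, so it has a limit $\calM_+$ at $T_+$. By \eqref{eq:zeta}, $e^{-it\Delta}\zeta(t)$ converges in $\dot H^1$ as $t\to T_+$.

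	\textbf{Step 1.} We construct the radiation, and show that the cylindrical form $g(t)$ of $u(t)-u_{\mathrm{rad}}(t)$ satisfies
	\begin{equation}\label{eq:PS}
		\lim_{t\to T_+}\|\calR(g(t))\|_{H^{-1}}=0.
	\end{equation}

	Suppose that $T_+=\infty$. Let $u_+\coloneqq\lim e^{-it\Delta}\zeta(t)$, and let $v_L(t)$ be the cylindrical form of $e^{it\Delta}u_+$. Then
	\begin{equation*}
		\calR(v)+(\kappa^2-\partial_s^2)v_L\to0\quad\text{in }H^{-1}.
	\end{equation*}
	For Schwartz data, $r^\kappa|e^{it\Delta}\psi_0|\lesssim t^{\kappa-d/2}=t^{-1}$. By density and \eqref{eq:sobolev}, $\|v_L(t)\|_{L^\infty}\to0$. Since $|f(v-v_L)-f(v)|\lesssim(|v|+|v_L|)|v_L|$, we get
	\begin{equation*}
		\calR(v-v_L)=\calR(v)+(\kappa^2-\partial_s^2)v_L+f(v-v_L)-f(v)\to0\quad\text{in }H^{-1}.
	\end{equation*}

	Suppose that $T_+<\infty$. By \eqref{eq:holder}, $v(t)$ converges weakly in $H^1$ to some $v_+$, which is the cylindrical form of a radial function $u_+$. Since $\zeta(t)$ converges in $\dot H^1$, $\calR(v(t))$ converges strongly in $H^{-1}$. The limit is $\calR(v_+)$, because $\calR$ is weakly sequentially continuous. Now \eqref{eq:splitting} gives \eqref{eq:PS} for $g(t)=v(t)-v_+$.

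	\textbf{Step 2.} We extract the bubbles. By \eqref{eq:PS} and Lemma~\ref{lem:PS}, every limit point of $\|g(t)\|_{H^1}^2/\|\calW\|_{H^1}^2$ as $t\to T_+$ is an integer. This function is bounded and continuous, so it converges to an integer $N$. Applying Lemma~\ref{lem:PS} along arbitrary sequences of times, we obtain
	\begin{equation*}
		\inf_{\theta_j,\lambda_j}\Big(\Big\|g(t)-\sum_{j=1}^Ne^{i\theta_j}\calW(\cdot-\log\lambda_j)\Big\|_{H^1}+\sum_{j=1}^{N-1}\frac{\lambda_j}{\lambda_{j+1}}\Big)\to0.
	\end{equation*}
	Choosing almost minimizing parameters gives \eqref{eq:resolution}, apart from the ratio $\lambda_N/\lambda_{N+1}$. If $T_+<\infty$, then $N\ge1$. Otherwise $u(t)$ would converge in $\dot H^1$, and the solution would extend beyond $T_+$.

	\textbf{Step 3.} We bound the largest scale, assuming $N\ge1$. Fix $\varphi\in C_c^\infty(\bbR)$ with $\int\calW\varphi=1$, and let $\varphi_t\coloneqq\varphi(\cdot-\log\lambda_N(t))$. Then
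	\begin{equation*}
		\Big|\int g(t)\varphi_t\,ds\Big|\to1,\qquad \|e^{-s}\varphi_t\|_{H^1}\lesssim\lambda_N(t)^{-1}.
	\end{equation*}
	If $T_+<\infty$, we apply \eqref{eq:holder} with $t_1=t$ and $t_2\to T_+$. This gives
	\begin{equation*}
		\lambda_N(t)^2\lesssim(T_+-t)(\calM_+-\calM(t))=o(T_+-t).
	\end{equation*}
	If $T_+=\infty$, suppose that $\lambda_N(t_n)^2\ge\delta t_n$ for some $\delta>0$ and $t_n\to\infty$. For fixed $T\ge t_0$ we have $\int v(T)\varphi_{t_n}\to0$, and also $\int v_L(t_n)\varphi_{t_n}\to0$. Applying \eqref{eq:holder} on $[T,t_n]$, we obtain $\delta\lesssim\calM_+-\calM(T)$. This is false for large $T$, and the proof is complete.
\end{proof}

\begin{rem}
	The converse stated after Theorem~\ref{thm:resolution} follows from \eqref{eq:sobolev}. The supremum norm of a sum of $N\ge1$ separating bubbles tends to $\max\calW=\amp(W)$. The radiation does not contribute to $\amp(u)$, because $\|v_L(t)\|_{L^\infty}\to0$ in the global case and $v_+(s)\to0$ as $s\to-\infty$ in the blow-up case.
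\end{rem}

\begin{proof}[Proof of Theorem~\ref{thm:rigidity}]
	Proposition~\ref{prop:monotone} applies on the whole lifespan with $s_0=\infty$, so $\calI(v(t))$ is nondecreasing. If $u_+=u_-=0$, then \eqref{eq:PS} and its backward version show that $\calR(v(t))\to0$ in $H^{-1}$ at both ends of the lifespan. By \eqref{eq:I small}, $\calI(v(t))$ tends to zero at both ends, and hence vanishes identically. By \eqref{eq:holder}, $u$ is stationary, so $u=e^{i\theta}W_\lambda$.

	Finally, suppose that $\{v(t)\}$ is precompact in $H^1$ modulo translations. If $T_+=\infty$, all translates of $v_L(t)$ tend weakly to zero. Thus $v_L(t)$ is asymptotically orthogonal in $H^1$ both to $v(t)$ and to the bubbles, and \eqref{eq:resolution} gives $u_+=0$. If $T_+<\infty$, at least one bubble escapes to $s=-\infty$ while $v_+$ stays fixed, so precompactness forces $v_+=0$. The same arguments give $u_-=0$.
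\end{proof}

\begin{rem}
	The amplitude bound enters only through Proposition~\ref{prop:coercive}, and we have not optimized $A_5$ and $A_6$. Besides the computation of these constants, the dimension enters in two ways. The condition $\kappa>1$ is needed for the weighted estimates of Section~\ref{sec:monotonicity}. The condition $p\ge2$ makes $|w|^{p-2}$ bounded and $f'$ locally Lipschitz.
\end{rem}

\begin{thebibliography}{99}

\bibitem{CW} T.~Cazenave and F.~B.~Weissler, The Cauchy problem for the critical nonlinear Schr\"odinger equation in $H^s$, \emph{Nonlinear Anal.} 14 (1990), 807--836.

\bibitem{CH} P.-H.~Chung and D.~Han, Shape oscillations and fixed-profile decompositions for the three-dimensional focusing energy-critical nonlinear Schr\"odinger equation, arXiv:2612.50874.

\bibitem{Dodson} B.~Dodson, Global well-posedness and scattering for the focusing, cubic Schr\"odinger equation in dimension $d=4$, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 52 (2019), 139--180.

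\bibitem{DKM1} T.~Duyckaerts, C.~Kenig and F.~Merle, Classification of radial solutions of the focusing, energy-critical wave equation, \emph{Camb. J. Math.} 1 (2013), 75--144.

\bibitem{DKM2} T.~Duyckaerts, C.~Kenig and F.~Merle, Soliton resolution for the radial critical wave equation in all odd space dimensions, \emph{Acta Math.} 230 (2023), 1--92.

\bibitem{DM} T.~Duyckaerts and F.~Merle, Dynamic of threshold solutions for energy-critical NLS, \emph{Geom. Funct. Anal.} 18 (2009), 1787--1840.

\bibitem{Jendrej} J.~Jendrej, Construction of two-bubble solutions for the energy-critical NLS, \emph{Anal. PDE} 10 (2017), 1923--1959.

\bibitem{JL} J.~Jendrej and A.~Lawrie, Soliton resolution for the energy-critical nonlinear wave equation in the radial case, \emph{Ann. PDE} 9 (2023), Paper No.~18.

\bibitem{JLX} J.~Jendrej, X.~Li and G.~Xu, Construction of two-bubble solutions for the energy-critical NLS in dimension 6, arXiv:2608.16186.

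\bibitem{KY} T.~Kato and K.~Yajima, Some examples of smooth operators and the associated smoothing effect, \emph{Rev. Math. Phys.} 1 (1989), 481--496.

\bibitem{KM} C.~Kenig and F.~Merle, Global well-posedness, scattering and blow-up for the energy-critical, focusing, non-linear Schr\"odinger equation in the radial case, \emph{Invent. Math.} 166 (2006), 645--675.

\bibitem{KV} R.~Killip and M.~Visan, The focusing energy-critical nonlinear Schr\"odinger equation in dimensions five and higher, \emph{Amer. J. Math.} 132 (2010), 361--424.

\bibitem{KVnotes} R.~Killip and M.~Visan, Nonlinear Schr\"odinger equations at critical regularity, in \emph{Evolution Equations}, Clay Math. Proc. 17, Amer. Math. Soc., 2013, 325--437.

\bibitem{KKO} K.~Kim, S.~Kwon and S.-J.~Oh, Soliton resolution for equivariant self-dual Chern--Simons--Schr\"odinger equation in weighted Sobolev class, arXiv:2202.07314.

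\bibitem{Kim} T.~Kim, Absence of non-threshold embedded eigenvalues for nonlinear Schr\"odinger equations, arXiv:2610.26111.

\bibitem{KimBlowup} T.~Kim, Smooth radial quantized Type II blow-up for the three-dimensional energy-critical nonlinear Schr\"odinger equation, arXiv:2610.26127.

\bibitem{LZ} D.~Li and X.~Zhang, Dynamics for the energy critical nonlinear Schr\"odinger equation in high dimensions, \emph{J. Funct. Anal.} 256 (2009), 1928--1961.

\bibitem{LS} B.~Liu and A.~Soffer, The large time asymptotics of nonlinear multichannel Schr\"odinger equations, arXiv:2501.07732.

\bibitem{MMYZZ} Z.~Ma, C.~Miao, K.~Yang, X.~Zhang and J.~Zheng, Threshold and below-threshold dynamics for the energy-critical NLS: the higher-kinetic-energy regime, arXiv:2610.22447.

\bibitem{NR} K.~Nakanishi and T.~Roy, Global dynamics above the ground state for the energy-critical Schr\"odinger equation with radial data, \emph{Commun. Pure Appl. Anal.} 15 (2016), 2023--2058.

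\bibitem{OP} C.~Ortoleva and G.~Perelman, Nondispersive vanishing and blow up at infinity for the energy critical nonlinear Schr\"odinger equation in $\bbR^3$, \emph{Algebra i Analiz} 25 (2013), 162--192.

\bibitem{Struwe} M.~Struwe, A global compactness result for elliptic boundary value problems involving limiting nonlinearities, \emph{Math. Z.} 187 (1984), 511--517.

\bibitem{Tao} T.~Tao, A (concentration-)compact attractor for high-dimensional non-linear Schr\"odinger equations, \emph{Dyn. Partial Differ. Equ.} 4 (2007), 1--53.

\bibitem{TV} T.~Tao and M.~Visan, Stability of energy-critical nonlinear Schr\"odinger equations in high dimensions, \emph{Electron. J. Differential Equations} (2005), No.~118.

\bibitem{Yin} Y.~Yin, Soliton resolution for the energy-critical nonlinear Ginzburg--Landau equation in the radial case, arXiv:2602.23398.

\bibitem{ZS} V.~E.~Zakharov and A.~B.~Shabat, Exact theory of two-dimensional self-focusing and one-dimensional self-modulation of waves in nonlinear media, \emph{Soviet Phys. JETP} 34 (1972), 62--69.

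\end{thebibliography}
\end{document}
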